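\documentclass[11pt,twoside]{article}

\usepackage[english]{babel}
\usepackage{amsmath,amssymb,enumerate,cite,hyperref}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newenvironment{proof}{{\noindent \it Proof.}}{\hfill $\square$ \vspace*{5mm}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\one}{\mathbf{1}}

\numberwithin{proposition}{section}
\numberwithin{equation}{section}

\title{Uniqueness without growth conditions for porous and fast diffusion on manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We characterize the Riemannian manifolds on which nonnegative solutions of the porous medium equation $\partial_tu=\Delta u^m$ are determined by their initial traces, with no condition at infinity. They are those on which $\Delta v=v^{1/m}$ has no two nontrivial nonnegative solutions with $v_1\le\sigma v_2$, $\sigma<1$. On all other manifolds uniqueness fails for every initial trace. We deduce the optimal lower bound of the form $\Ric\ge-c\,r^{-2}$ for uniqueness, and we show that uniqueness fails on every manifold of exponential growth with a cocompact isometry group. For the fast diffusion equation we prove uniqueness under Grigor'yan's volume test, without curvature assumptions, and we show that stochastic completeness is not enough.
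\end{abstract}

\section*{Introduction.}
In Euclidean space, the Cauchy problem for the diffusion equation
\[
\partial_tu=\Delta u^m
\]
needs no condition at infinity in the class of nonnegative solutions. For $m=1$ this goes back to Widder \cite{W}. For the porous medium equation (PME), $m>1$, it is the theorem of Dahlberg and Kenig \cite{DK}, which completes the work of Aronson and Caffarelli \cite{AC} and of B\'enilan, Crandall and Pierre \cite{BCP}. For the fast diffusion equation (FDE), $0<m<1$, Herrero and Pierre \cite{HP} proved it for strong solutions of arbitrary sign.

On manifolds the linear case is well understood. Widder's theorem holds on a complete manifold if $\Ric\ge-C(1+r^2)$, where $r$ is the distance from a fixed point, see \cite{LY,IM}. Bianchi and Setti \cite{BS} took up the nonlinear equations on complete $d$-dimensional manifolds with
\begin{equation}\label{eq:Ric}
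\Ric\ge-(d-1)\frac{\kappa^2}{(1+r^2)^{\alpha/2}},\qquad \alpha\in[-2,2].
\end{equation}
By means of Laplacian cut-offs they proved uniqueness for strong $L^1$ solutions of the PME subject to an integral growth condition. They also extended the Herrero--Pierre theorem to the case $\kappa=0$, and to the case $\alpha=2$ when $m$ exceeds a critical exponent $m_c$.

The other uniqueness theorems for the PME on manifolds that we know of in the literature also restrict the size of the solution. They concern solutions with finite mass \cite{GMPmeasure} or prescribed pointwise growth \cite{GMPlarge} on Cartan--Hadamard manifolds, and bounded solutions, whose uniqueness is equivalent to stochastic completeness \cite{GIMP}. See also \cite{GMoP} for existence when $\Ric\ge0$, and \cite{GMPS} for a Widder theory in $\R^d$ with weights. Some restriction is needed in general, since V\'azquez \cite{Vhyp} found an explicit nontrivial nonnegative solution with zero initial trace on hyperbolic space. This raises the question of which manifolds obey the Dahlberg--Kenig theorem.

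We answer this question for arbitrary Riemannian manifolds. The answer is in terms of the elliptic equation
\begin{equation}\label{eq:E}
\Delta v=v^{1/m},\qquad v\ge0,
\end{equation}
which governs the separable solutions $((m-1)(T-t))^{-1/(m-1)}v^{1/m}$ of the PME. If two nontrivial solutions of \eqref{eq:E} satisfy $v_1\le\sigma v_2$ with $\sigma<1$, then there are two separable solutions of which the one with the smaller initial datum blows up first. Our main result is that this is the only obstruction to uniqueness, for all nonnegative distributional solutions and all measure data. When the obstruction is present, uniqueness fails for every initial trace.

The criterion can be checked. We show that the Dahlberg--Kenig theorem holds on every complete manifold which satisfies, outside a compact set,
\begin{equation}\label{eq:kstar}
\Ric\ge-(d-1)\frac{\kappa_*^2}{r^2},\qquad \kappa_*^2=\frac{(m+1)\,(d(m-1)+2)}{(d-1)^2(m-1)^2},
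\end{equation}
and that $\kappa_*$ cannot be increased. This settles the problem for all values of $\alpha$ and $\kappa$ in \eqref{eq:Ric}. We also show that uniqueness fails on every manifold of exponential volume growth with a cocompact isometry group. Thus on a connected Lie group it holds if and only if the growth is polynomial, although the linear theorem holds on all of them.

For the FDE, Grillo, Muratori and Punzo \cite{GMPfast} went beyond \cite{BS}. They obtained uniqueness under a much weaker pointwise bound on the radial Ricci curvature, by comparison with suitable stochastically complete models. For bounded solutions, stochastic completeness is necessary and sufficient \cite{GIM}. We prove that the Herrero--Pierre theorem holds under Grigor'yan's volume test alone, and that it can fail on a complete and stochastically complete manifold.

Section \ref{sec:def} fixes the notation and recalls the standard facts that we use. Section \ref{sec:main} contains the characterization, Theorem \ref{thm:main}. Its proof uses a maximum principle for the time integral of $u^m$ and an approximation result, which are proved in Subsection \ref{sec:aux}. Section \ref{sec:geo} gives the geometric consequences, Theorems \ref{thm:ricci} and \ref{thm:groups}. Section \ref{sec:fde} deals with the FDE.

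\section{Basic definitions and assumptions}\label{sec:def}

We let $M$ be a connected noncompact Riemannian manifold without boundary, of dimension $d\ge2$. Completeness is assumed only in Sections \ref{sec:geo} and \ref{sec:fde}, where $r=\mathrm{dist}(\cdot,o)$ and $B_R=B_R(o)$. Differential inequalities are meant in the sense of distributions, and inequalities between functions hold almost everywhere. A \emph{regular domain} $\Omega$ is a connected, relatively compact open set with smooth boundary, and $G_\Omega$ is the Dirichlet Green operator of $-\Delta$ on it. We fix an exhaustion of $M$ by regular domains $\Omega_k\Subset\Omega_{k+1}$. Except in Section \ref{sec:fde}, $m>1$ and $m'=m/(m-1)$.

\begin{definition}[Widder property]
A solution of the PME on $(0,T)$ is a function $0\le u\in L^m_\loc(M\times(0,T))$ with $\partial_tu=\Delta u^m$. It has initial trace $\mu$, a nonnegative Radon measure, if
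\[
\operatorname*{ess\,lim}_{t\downarrow0}\int_M u(t)\psi=\int_M\psi\,d\mu\qquad\text{for all }\psi\in C_c^\infty(M).
\]
We say that $M$ has the Widder property, for the exponent $m$, if any two solutions with the same initial trace coincide as long as both are defined.
\end{definition}

\begin{definition}[Separated pairs]
A profile is a solution $v\in C^2(M)$ of \eqref{eq:E} with $v\not\equiv0$. Two profiles form a separated pair if $v_1\le\sigma v_2$ for some constant $\sigma<1$.
\end{definition}

If $u$ has initial trace $\mu$, then $W(t)=\int_0^tu^m$ satisfies $\mu+\Delta W=u=(\partial_tW)^{1/m}$, see Lemma \ref{lem:int}. We give a name to the supersolutions of this equation.

\begin{definition}[Majorants]
A $\mu$-majorant on $[0,T)$ is a function $S\in W^{1,1}_\loc([0,T);L^1_\loc(M))$ such that $S\ge0$, $\partial_tS\ge0$ and $\mu+\Delta S(t)\le(\partial_tS(t))^{1/m}$ for a.e.\ $t$.
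\end{definition}

Besides interior elliptic estimates, we use the following standard facts.

\begin{enumerate}
\item[(F1)] \emph{Kato's inequality} \cite{Br,PVV}. If $w,g\in L^1_\loc$ and $\Delta w\ge g$, then $\Delta w_+\ge g\one_{\{w>0\}}$.

\item[(F2)] \emph{Local potential theory.} Let $c\ge0$ be a bounded function and $\nu\ge0$ a Radon measure. If $Z\ge0$ and $(c-\Delta)Z\ge\nu$, then in every regular domain $Z$ dominates the Dirichlet Green potential of $\nu$ for $c-\Delta$. If $\Delta w\ge-C(1+w_+)$, then $w$ is locally bounded above in terms of $C$ and of the local $L^1$ norms of $w_+$. A locally bounded function whose Laplacian is locally bounded on one side belongs to $H^1_\loc$.

\item[(F3)] \emph{The Dirichlet problem} (\cite[Chapter 5]{Vbook}; for manifolds see \cite{GMPlarge,GIMP}). Let $\Omega$ be regular, $0\le f\in L^\infty(\Omega)$ and $0\le\varphi\in C^2(\overline\Omega)$. The PME has a unique bounded weak solution $u\in C([0,\infty);L^1(\Omega))$ with $u(0)=f$ and $u^m-\varphi\in L^2_\loc([0,\infty);H^1_0(\Omega))$. It is nonnegative, and nondecreasing with respect to $f$ and $\varphi$.
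\end{enumerate}

In (F3), comparing $u$ with $\lambda^{1/(m-1)}u(\cdot,\lambda t)$ for $\lambda>1$ gives the B\'enilan--Crandall inequality \cite{BC}:
\begin{equation}\label{eq:BC}
t\mapsto t^{1/(m-1)}u(t)\quad\text{is nondecreasing.}
\end{equation}
Moreover $\int_0^tu^m=t\hat\varphi+G_\Omega(f-u(t))$, where $\hat\varphi$ is the harmonic extension of $\varphi|_{\partial\Omega}$. So this integral is continuous on $\overline\Omega\times[0,\infty)$ and equals $t\varphi$ on $\partial\Omega$.

Finally we fix an approximation scheme. Given $\mu$, choose $\epsilon_k\downarrow0$ with $\epsilon_k\mu(\Omega_k)\to0$. With $P^k_t$ the Dirichlet heat semigroup of $\Omega_k$, set
\[
f_k=P^k_{\epsilon_k}\mu,\qquad e_k=\int_0^{\epsilon_k}P_t^k\mu\,dt .
\]
For $0\le\varphi\in C^2(M)$, let $u_k^\varphi$ be the solution given by (F3) in $\Omega_k$ with data $f_k$ and $\varphi$, and let $W_k^\varphi(t)=\int_0^t(u_k^\varphi)^m$. Since $\Delta e_k=f_k-\mu$,
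\begin{equation}\label{eq:approx}
u_k^\varphi(t)=\mu+\Delta\big(W_k^\varphi(t)+e_k\big)\ \text{ in }\Omega_k,\qquad \|e_k\|_{L^1(\Omega_k)}\to0 .
\end{equation}

\section{On the uniqueness of nonnegative solutions of the PME.}\label{sec:main}

We state and prove the main result at once. The lemmas quoted in its proof do not depend on it and are collected in Subsection \ref{sec:aux}. The idea of comparing potentials after a shift in time comes from Pierre \cite{P}.

\begin{theorem}\label{thm:main}
Let $M$ be any connected noncompact Riemannian manifold and let $m>1$. The following are equivalent.
\begin{enumerate}[(a)]
\item $M$ has the Widder property.
\item For some measure $\mu$ which is the initial trace of a solution, any two solutions with initial trace $\mu$ coincide for small times.
\item $M$ carries no separated pair.
\end{enumerate}
In particular, uniqueness for the datum $\mu=0$ implies uniqueness for all data.
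\end{theorem}

\begin{proof}
Clearly (a) implies (b), with $\mu=0$.

\medskip\noindent\textbf{(b) implies (c).}
Assume that there is a separated pair, and let $\varphi$ and $X$ be given by Lemma \ref{lem:X}. Let $\mu$ be the initial trace of any solution. By Lemmas \ref{lem:int} and \ref{lem:avg} there is $0\le Z_0\in L^1_\loc(M)$ with $\mu+\Delta Z_0\le CZ_0^{1/m}$. Then $Z=Z_0+\varphi$ satisfies $\mu+\Delta Z\le(C+1)Z^{1/m}$. If $a'=((C+1)a)^m$ and $a(0)=1$, then $S=a(t)Z$ is a $\mu$-majorant as long as $a$ is finite, and $S(0)\ge\varphi$. By Proposition \ref{prop:approx}, along a common subsequence, $u_k^0$ and $u_k^\varphi$ converge to solutions $u^0$ and $u^\varphi$ with initial trace $\mu$ on an interval $(0,T')\subset(0,1)$.

For $\eta>0$ we apply Lemma \ref{lem:max} in $\Omega_k\times(0,T')$ to
\[
D=W_k^0+X-W_k^\varphi-\eta,\qquad g=\Delta D=u_k^0+\Delta X-u_k^\varphi .
\]
Here $g$ is bounded. The function $D$ is continuous, and it is at most $-\eta$ at $t=0$ and on $\partial\Omega_k$, because $X(t)\le t\varphi$. Since $W^0_k\le W_k^\varphi$, we have $X>0$ on $\{D>0\}$, and so $\Delta X\ge\varphi^{1/m}$ there. If in addition $g<0$, then
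\[
(u_k^\varphi)^m\ge(u_k^0+\varphi^{1/m})^m\ge(u_k^0)^m+\varphi,
\]
which means $\partial_tD\le0$. Hence $D\le0$, and in the limit
\[
\int_0^t(u^\varphi)^m\ge\int_0^t(u^0)^m+X(t).
\]
As $X(t)_+\not\equiv0$, the two solutions differ on every interval $(0,t)$. So (b) fails.

\medskip\noindent\textbf{(c) implies (a).}
Let $u$ be a solution on $(0,T)$, $T<\infty$, with initial trace $\mu$. By Lemma \ref{lem:int}, $W(t)=\int_0^tu^m$ is a $\mu$-majorant. Let $\underline u$ be any limit point of $\{u_k^0\}$, as in Proposition \ref{prop:approx}, and let $\underline W(t)=\int_0^t\underline u^m$. Then $\underline W\le W$. We prove the opposite inequality. This gives $u=\lim u_k^0$, so that $u$ is determined by $\mu$.

\emph{Step 1: a weight.} Fix $T_1,\delta>0$ and $s$ with $T_1+2\delta<s<T$. Let $\overline W$ be the average of $W$ defined in Lemma \ref{lem:avg}, and put $Z=1+c\,\overline W(0)$. If $c>0$ is small enough, then
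\[
Z\ge1,\qquad\Delta Z\le Z^{1/m}.
\]
The same lemma bounds $W(T_1+2\delta)$ by a multiple of $Z$. By \eqref{eq:BC}, for $0\le t\le T_1$ the function $\underline u(t+\delta)^m$ is at most a fixed multiple of $\underline W(T_1+2\delta)$. So there is a constant $A$ with
\begin{equation}\label{eq:A}
W(t)\le AZ,\qquad \underline u(t+\delta)\le AZ^{1/m}\qquad\text{for }0\le t\le T_1 .
\end{equation}

\emph{Step 2: barriers at infinity.} Let $V=Z^{1/m-1}\in(0,1]$ and $L=2V-\Delta$. Then $\nu=LZ$ is a nonnegative Radon measure. Let $G^L_k$ be the Dirichlet Green operator of $L$ in $\Omega_k$, and extend $\pi_k=G_k^L\nu$ by zero. By (F2), $0\le\pi_k\le\pi_{k+1}\le Z$. For $0\le\psi\in C_c^\infty(M)$ the maximum principle gives $G_k^L(L\psi)\le\psi$ in $\Omega_k$. Hence $L\pi_k\le\nu$ on $M$, with equality in $\Omega_k$. Thus $Z_k=Z-\pi_k$ satisfies
\[
\Delta Z_k\le2VZ_k\ \text{ on }M,\qquad Z_k=Z\ \text{ outside }\Omega_k,
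\]
and decreases to a function $Y$ with $0\le Y\le Z$ and $\Delta Y=2VY$.

We claim that $Y=0$. If not, multiply $Y$ by a constant so that $\operatorname{ess\,sup}Y/Z=1$. Then $y=(3Y-2Z)_+$ is nontrivial, $y\le Z$, and by (F1)
\[
\Delta y\ge(6VY-2Z^{1/m})\one_{\{y>0\}}\ge2Z^{1/m}\one_{\{y>0\}}\ge2y^{1/m}.
\]
So both $y$ and $\sigma y$, where $\sigma=2^{-m'}$, are subsolutions of \eqref{eq:E}. Lemma \ref{lem:subsuper} gives a profile $v_2$ with $y\le v_2\le Z$. Since $\sigma v_2$ is a supersolution, the lemma also gives a profile $v_1$ with $\sigma y\le v_1\le\sigma v_2$. This contradicts (c). Therefore $Z_k\downarrow0$.

\emph{Step 3: comparison.} For $0\le t\le T_1$ let $F(t)=W(t)-\underline W(t+\delta)$ and $\hat u(t)=\underline u(t+\delta)$. Then $\Delta F=u-\hat u\ge-\hat u$. Since $\hat u$ is locally bounded, (F2) shows that $F$ is bounded above on $\Omega_{k+1}\times(0,T_1)$. On this cylinder we apply Lemma \ref{lem:max} to
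\[
D=F-\Phi,\qquad g=u-\hat u-2V\Phi,\qquad\text{where }\Phi=Ae^{\Lambda t}Z_k,\quad\Lambda=2m(3A)^{m-1}.
\]
We have $\Delta D\ge g$ and $D(0)\le0$, and $D\le0$ outside $\Omega_k$ by \eqref{eq:A}. On $\{D>0\}$ we have $\Phi<F$, so $g$ is bounded below and $V\Phi\le AZ^{1/m}$ there. If in addition $g<0$, then $u<\hat u+2V\Phi\le3AZ^{1/m}$, and
\[
\partial_tF=u^m-\hat u^m\le m(3AZ^{1/m})^{m-1}\,2V\Phi=\Lambda\Phi=\partial_t\Phi .
\]
Hence $F\le Ae^{\Lambda t}Z_k$. Letting $k\to\infty$ gives $W(t)\le\underline W(t+\delta)$. We conclude by letting $\delta\downarrow0$ and $T_1\uparrow T$.
\end{proof}

\begin{remark}\label{rem:main}
The proof shows that, under (c), every solution with an initial trace is locally bounded and satisfies \eqref{eq:BC}. In $\R^d$, the local boundedness of distributional solutions is due to Dahlberg and Kenig \cite{DK2}. Also, Step 2 with $Z=1$ shows that the Widder property implies stochastic completeness. The converse is false, by \cite{Vhyp} or by the examples of Section \ref{sec:geo}.
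\end{remark}

\subsection{Auxiliary results.}\label{sec:aux}

The first lemma replaces the classical argument at a maximum point, which is not available for functions that are merely integrable. Its proof is modelled on the Lewy--Stampacchia inequality for the obstacle problem.

\begin{lemma}\label{lem:max}
Let $\Omega$ be a regular domain, $D\in W^{1,1}(0,T;L^1(\Omega))$ and $g\in L^1(\Omega\times(0,T))$, with $\Delta D(t)\ge g(t)$ for a.e.\ $t$. Assume that
\begin{enumerate}[(i)]
\item $D(0)\le0$, and $D\le0$ outside a fixed compact subset of $\Omega$;
\item $g$ is bounded below on $\{D>0\}$;
\item $\partial_tD\le0$ on $\{D>0,\ g<0\}$.
\end{enumerate}
Then $D\le0$.
\end{lemma}

\begin{proof}
Choose $A>0$ with $g\ge-A$ on $\{D>0\}$, and define
\[
E(t)=\max\Big\{\int_\Omega\nu\,\big(D(t)-\tfrac12G_\Omega\nu\big):\ \nu\in L^\infty(\Omega),\ 0\le\nu\le A\Big\}.
\]
The maximum is attained, since the functional is weak$^*$ continuous on this weak$^*$ compact set. We have $E\ge0$, $E(0)=0$ and $|E(t)-E(s)|\le A\|D(t)-D(s)\|_1$, so $E$ is absolutely continuous.

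Fix a time $t$ at which $E$ and $D$ are differentiable and the hypotheses hold, and let $\nu$ be a maximizer. From $E(s)-E(t)\ge\int\nu\,(D(s)-D(t))$ for all $s$ we get
\[
E'(t)=\int_\Omega\nu\,\partial_tD(t).
\]
We show that this is nonpositive. We may assume $\nu\not\equiv0$, so that $G_\Omega\nu>0$. Put $w=D(t)-G_\Omega\nu$. Then $\{w\ge0\}\subset\{D(t)>0\}$ and $\Delta w\ge g+\nu$. Maximality gives $\nu=A$ on $\{w>0\}$ and $\nu=0$ on $\{w<0\}$. By (F1), $\Delta w_+\ge(g+A)\one_{\{w>0\}}\ge0$. Since $w_+$ has compact support, $w_+=0$. Applying (F1) to $w+\epsilon$ and letting $\epsilon\downarrow0$, we now find
\[
0=\Delta w_+\ge(g+\nu)\one_{\{w=0\}}.
\]
So on $\{\nu>0\}\subset\{w=0\}$ we have $g<0$ and $D>0$, and (iii) gives $E'(t)\le0$.

Thus $E\equiv0$. Choosing $\nu=\epsilon\one_{\{D(t)>0\}}$ and letting $\epsilon\downarrow0$ gives $\int D(t)_+=0$.
\end{proof}

\begin{lemma}\label{lem:int}
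Let $u$ be a solution on $(0,T)$ with initial trace $\mu$. Then $u^m\in L^1_\loc(M\times[0,T))$, and $W(t)=\int_0^tu^m$ satisfies $\mu+\Delta W(t)=u(t)$ for a.e.\ $t$. In particular $W$ is a $\mu$-majorant.
\end{lemma}

\begin{proof}
We discard a null set of times, so that $W_s(t)=\int_s^tu^m$ satisfies $\Delta W_s(t)=u(t)-u(s)$. It is enough to prove the integrability and then let $s\downarrow0$.

Take regular domains $U\Subset\Omega\Subset\Omega'$ and write $G=G_{\Omega'}$. Since $u$ has an initial trace, $\int_{\Omega'}Gu(s)\le C_0$ for small $s$. If $u^m$ is not integrable over $U$ near $t=0$, there are arbitrarily small $s<t$ with
\[
C_0+1\le\int_UW_s(t)\le C_0+2 .
\]
The function $W_s(t)+Gu(t)$ is nonnegative and superharmonic in $\Omega'$. By the weak Harnack inequality it is bounded in $L^1_\loc(\Omega')$, independently of $s$ and $t$. Hence the subharmonic functions $W_s(\tau)-Gu(s)$, $s<\tau<t$, are bounded above in $\Omega$ by a constant $C_1>0$ independent of $s$ and $t$. Fix a smooth $\zeta\ge0$ with $\zeta=0$ on $U$ and $\zeta=C_1$ near $\partial\Omega$. Lemma \ref{lem:max} applies in $\Omega\times(s,t)$ to
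\[
D(\tau)=W_s(\tau)-Gu(s)-\zeta-(\tau-s)\|\Delta\zeta\|_\infty^m,\qquad g=u-\Delta\zeta .
\]
It gives $\int_UW_s(t)\le C_0+t\,\|\Delta\zeta\|_\infty^m\vol U$, a contradiction for small $t$.
\end{proof}

\begin{lemma}\label{lem:avg}
Let $S$ be a $\mu$-majorant on $[0,T)$, let $0<s<T$ and $\theta(\tau)=(1-\tau/s)^{m'}$. For $0\le t<T-s$ set
\[
\overline S(t)=\int_0^s|\theta'(\tau)|\,S(t+\tau)\,d\tau,\qquad
\xi(t)=\int_0^s|\theta'(\tau)|\,(\partial_tS(t+\tau))^{1/m}\,d\tau .
\]
Then $S(t)\le\overline S(t)\le S(t+s)$, $\ \overline S(0)\ge\theta(\tau)S(\tau)$ for $0\le\tau<s$, and
\[
\mu+\Delta\overline S(t)\le\xi(t),\qquad \xi^m\le\partial_t\overline S,\qquad \xi(t)\le m'\big(\overline S(t)/s\big)^{1/m}.
\]
\end{lemma}

\begin{proof}
The weight $|\theta'|$ has integral one, and an integration by parts gives
\[
\overline S(t)=S(t)+\int_0^s\theta(\tau)\,\partial_tS(t+\tau)\,d\tau .
\]
All the claims except the last follow from these two facts and Jensen's inequality. For the last one note that $|\theta'|=m's^{-1}\theta^{1/m}$. Thus $\xi/m'$ is the mean of $(\theta\,\partial_tS)^{1/m}$ over $(0,s)$, and Jensen's inequality applies again.
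\end{proof}

\begin{proposition}\label{prop:approx}
Let $S$ be a $\mu$-majorant on $[0,T)$, $T<\infty$, and let $\varphi\in C^2(M)$ satisfy $0\le\varphi\le S(0)$. Put $T'=T$ if $\varphi=0$, and $T'=\min\{1,4^{-m}T\}$ otherwise. Then $\{u_k^\varphi\}$ is relatively compact in $L^m_\loc(M\times[0,T'))$. Every limit point $u$ is a solution with initial trace $\mu$, is locally bounded in $M\times(0,T')$ and satisfies \eqref{eq:BC}. If $\varphi=0$, then also $\int_0^tu^m\le S(t)$.
\end{proposition}

\begin{proof}
We omit the superscript $\varphi$.

\emph{Step 1: an upper bound.} Let $\lambda>1$ and $s,\eta,T_1>0$ satisfy $\lambda^{m-1}T_1+s<T$ and $T_1\varphi\le(\lambda-\sqrt\lambda)S(0)$. We claim that, for large $k$,
\begin{equation}\label{eq:upper}
W_k(t)\le\lambda\big(S(\lambda^{m-1}t+s)+\eta\big)\qquad\text{in }\Omega_k,\quad0\le t\le T_1 .
\end{equation}
Let $\Sigma(t)=\overline S(\lambda^{m-1}t)+\eta$. By Lemma \ref{lem:avg}, $(j-\Delta)\Sigma(0)\ge\mu$ with $j=m's^{-1/m}\eta^{1/m-1}$. So (F2) gives, for large $k$,
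\[
e_k\le e^{j\epsilon_k}\int_0^\infty e^{-jt}P_t^k\mu\,dt\le\sqrt\lambda\,\Sigma(0).
\]
Set $D=W_k+e_k-\lambda\Sigma$ and $g(t)=u_k(t)-\lambda\xi(\lambda^{m-1}t)$. By \eqref{eq:approx} and Lemma \ref{lem:avg},
\[
\Delta D\ge g+(\lambda-1)\mu\ge g,\qquad\partial_tD\le u_k^m-\big(\lambda\xi(\lambda^{m-1}t)\big)^m .
\]
In particular $\partial_tD\le0$ on $\{g<0\}$. Moreover $D\le W_k-(\lambda-\sqrt\lambda)\Sigma$. Since $W_k$ is continuous and equals $t\varphi$ on $\partial\Omega_k$, this shows that $D\le0$ at $t=0$ and near $\partial\Omega_k$. It also shows that $\Sigma$, and hence $\xi(\lambda^{m-1}t)$, is bounded on $\{D>0\}$. Lemma \ref{lem:max} now gives $D\le0$, and \eqref{eq:upper} follows.

If $\varphi=0$ we may take any $T_1<T$, with $\lambda$ close to $1$ and $s$ small. Otherwise we take $\lambda=4$, $s=T/2$ and $T_1=T'$. In both cases $\{W_k(t)\}$ is bounded in $L^1_\loc(M)$ for each $t<T'$.

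\emph{Step 2: compactness.} Fix $T_2<T'$. The bounds below are uniform for large $k$ and $0<t\le T_2$. By \eqref{eq:approx}, $u_k(t)$ is bounded in $L^1_\loc(M)$. By \eqref{eq:BC} and Step 1, $w=tu_k(t)^m$ is bounded in $L^1_\loc(M)$ and satisfies
\begin{equation}\label{eq:ell}
\Delta w\ge-\frac{u_k(t)}{m-1}.
\end{equation}
So $\Delta w$ is a measure with locally bounded total variation, and $w$ is bounded in $W^{1,q}_\loc(M)$ for some $q>1$. In particular $\|u_k(t)\|_{L^{mq}(K)}\le Ct^{-1/m}$ for compact $K$. Interpolation with the $L^1$ bound gives
\begin{equation}\label{eq:theta}
\int_Ku_k(t)^m\le Ct^{-\vartheta}\qquad\text{for some }\vartheta<1 .
\end{equation}
By Rellich's theorem, every subsequence has a further subsequence that converges in $L^m_\loc(M)$ at all rational times in $(0,T')$. By \eqref{eq:BC} it converges at all but countably many times. By \eqref{eq:theta} and dominated convergence it converges in $L^m_\loc(M\times[0,T'))$.

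By \eqref{eq:approx} the limit satisfies $u(t)=\mu+\Delta\int_0^tu^m$, so it is a solution with initial trace $\mu$. It inherits \eqref{eq:BC}. It is locally bounded by \eqref{eq:ell} and (F2), since $u_k\le1+u_k^m$. When $\varphi=0$, we let $k\to\infty$ in \eqref{eq:upper}, and then $\lambda\downarrow1$ and $s,\eta\downarrow0$.
\end{proof}

\begin{lemma}\label{lem:subsuper}
Let $0\le y\le Z$ be in $L^1_\loc(M)$, with $y\not\equiv0$, $\Delta y\ge y^{1/m}$ and $\Delta Z\le Z^{1/m}$. Then there is a profile $v$ with $y\le v\le Z$.
\end{lemma}

\begin{proof}
By (F1) and (F2), $y\in L^\infty_\loc\cap H^1_\loc$, and $\min\{Z,N\}$ is a supersolution in $H^1_\loc$ for every $N>0$. Let $v_k$ minimize $\int_{\Omega_k}\frac12|\nabla v|^2+\frac m{m+1}v_+^{1+1/m}$ over $y+H^1_0(\Omega_k)$. The weak comparison principle, with $N>\sup_{\Omega_k}y$, gives $y\le v_k\le Z$. Being subharmonic, the $v_k$ are locally uniformly bounded. By elliptic estimates a subsequence converges in $C^2_\loc(M)$.
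\end{proof}

\begin{lemma}\label{lem:X}
Suppose that $M$ carries a separated pair. Then there are a positive multiple $\varphi$ of a profile, with $\Delta\varphi\le\varphi^{1/m}$, and a function $X_0\le0$ in $C^2(M)$, such that $X(t)=X_0+t\varphi$ satisfies, for $0<t\le1$,
\[
X(t)_+\not\equiv0,\qquad\Delta X(t)\ge\varphi^{1/m}\ \text{ on }\{X(t)>0\}.
\]
\end{lemma}

\begin{proof}
Let $\sigma\in(0,1)$ be the least constant with $v_1\le\sigma v_2$. Put
\[
\omega=\sigma v_2,\qquad\epsilon=\big(\tfrac12(1-\sigma^{1/m'})\big)^m<\tfrac12,\qquad\varphi=\epsilon\omega,\qquad X(t)=v_1-(1-\epsilon t)\omega .
\]
Then $\Delta\varphi\le\varphi^{1/m}$ because $\epsilon\sigma<1$, and $X(t)_+\not\equiv0$ by the minimality of $\sigma$. On $\{X(t)>0\}$ we have $v_1^{1/m}\ge(1-\epsilon t)\omega^{1/m}$, while $\Delta\omega=\sigma^{1/m'}\omega^{1/m}$. Hence $\Delta X(t)\ge(1-\epsilon t)(1-\sigma^{1/m'})\omega^{1/m}\ge\varphi^{1/m}$ there.
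\end{proof}

\section{Applications. Ricci curvature, volume growth and the Widder property.}\label{sec:geo}

From now on $M$ is complete. We use Moser's Harnack inequality in the following form, see \cite[Chapter 5]{SC}. Let $w>0$ satisfy $0\le\Delta w\le\rho^{-2}w$ in $B_{2\rho}(x)$. If $\Ric\ge-K\rho^{-2}$ on this ball, then $\sup_{B_\rho(x)}w\le C\inf_{B_\rho(x)}w$ with $C=C(d,K)$. The same holds, with one constant for all balls, if $M$ satisfies volume doubling and the scale-invariant Poincar\'e inequality. If $v$ solves \eqref{eq:E} in $B_{2\rho}(x)$, we may take $w=v+\rho^{2m'}$, and in either case we get
\begin{equation}\label{eq:harnack}
\sup_{B_\rho(x)}v\le C\Big(\inf_{B_\rho(x)}v+\rho^{2m'}\Big).
\end{equation}

Both of our positive results follow from the next lemma, whose proof is a weighted energy estimate of Tikhonov type.

\begin{lemma}\label{lem:crit}
Let $\varrho=e+r^2$. Assume that $\vol B_R$ grows at most polynomially, and that every profile satisfies $v\le C(\varrho\log\varrho)^{m'}$, with $C$ depending on $v$. Then $M$ has the Widder property.
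\end{lemma}

\begin{proof}
Suppose not. By Theorem \ref{thm:main} we may take $\varphi$ and $X$ as in Lemma \ref{lem:X}. Let $Y=X_+$, so that $Y\le\varphi$. On $\{X>0\}$, for some constant $A$,
\[
\partial_tX=\varphi\le\varphi^{1/m'}\Delta X\le A\varrho\log\varrho\ \Delta X .
\]
For compactly supported Lipschitz $\zeta$, integration by parts gives $\int Y\zeta^2\Delta X\le\int Y^2|\nabla\zeta|^2$. Since $\varphi$ and the volume grow polynomially, this extends to $\zeta=\varrho^{-n}$ for all $n\ge n_0$, with $n_0$ so large that all the integrals below converge. As $|\nabla\varrho|^2\le4\varrho$,
\[
\int_M\frac{Y\,\partial_tX}{\varrho\log\varrho}\,\varrho^{-2n}\le4An^2\int_MY^2\varrho^{-2n-1}.
\]
Let $n(t)$ solve $n'=4An^2$, $n(0)=n_0$. For small $t$,
\[
\frac d{dt}\int_M\frac{Y^2\varrho^{-2n(t)}}{\varrho\log\varrho}\le(8An^2-2n')\int_MY^2\varrho^{-2n-1}=0 .
\]
Since $Y(0)=0$, we get $Y(t)=0$ for small $t>0$. This contradicts Lemma \ref{lem:X}.
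\end{proof}

\subsection{The sharp lower bound on the Ricci curvature.}

\begin{theorem}\label{thm:ricci}
Let $m>1$ and let $\kappa_*$ be as in \eqref{eq:kstar}.
\begin{enumerate}[(i)]
\item If $M$ is complete and $\Ric\ge-(d-1)\kappa_*^2r^{-2}$ outside a compact set, then $M$ has the Widder property.
\item If $\alpha=2$ and $\kappa>\kappa_*$, or if $\alpha<2$ and $\kappa>0$, there is a complete rotationally symmetric metric on $\R^d$ which satisfies \eqref{eq:Ric} and does not have the Widder property.
\end{enumerate}
\end{theorem}

\begin{proof}
Note that $\kappa_*^2=b_*(b_*+1)$, where $(d-1)b_*=\frac{m+1}{m-1}$.

\medskip\noindent\textbf{Part (i).}
Write $b=b_*$ and $p=2m'$, so that $(d-1)b=p-1$. The volume growth is polynomial by the Bishop--Gromov theorem, so by Lemma \ref{lem:crit} it suffices to bound an arbitrary profile $v$. Let the curvature bound hold for $r\ge R_0\ge1$, and fix $x$ with $r(x)=R\ge4R_0$.

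As in \cite[Proposition 2.8]{BS}, we use comparison from the far point $x$. Let $s=\mathrm{dist}(x,\cdot)$ and $\rho=R-s$. Since $r\ge\rho$, we have $\Ric\ge-(d-1)b(b+1)\rho^{-2}$ on the ball $\{\rho>R_0\}$. With $z=1-s/R$, the function $h(s)=z^{-b}-z^{b+1}$ solves $h''=b(b+1)\rho^{-2}h$ with $h(0)=0$. For $0<z\le3/4$,
\[
\frac{h'}h=\frac b\rho+\frac{(2b+1)z^{2b+1}}{\rho\,(1-z^{2b+1})}\le\frac b\rho+\frac{4(2b+1)}R .
\]
Laplacian comparison \cite[Theorem 2.4]{PRSbook} then gives, with $c_0=4(d-1)(2b+1)$,
\[
\Delta\rho\ge-\frac{p-1}\rho-\frac{c_0}R\qquad\text{weakly in }\mathcal A=\{R_0<\rho<3R/4\}.
\]

For $\rho\ge R_0$ let $\ell=\log(\rho/R_0)$ and $\psi_0(\rho)=\rho^p\ell^{m'}$. Since $p-2=p/m$ and $m'-1=m'/m$,
\[
\psi_0''-\frac{p-1}\rho\psi_0'=\rho^{p-2}\big(pm'\ell^{m'-1}+m'(m'-1)\ell^{m'-2}\big)\ge\psi_0^{1/m}\qquad\text{for }\rho>R_0 .
\]
Put $\psi(\rho)=\int_{R_0}^\rho e^{c_0t/R}\psi_0'(t)\,dt$. In $\mathcal A$ we have $\psi_0\le\psi\le e^{c_0}\psi_0$ and
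\[
\Delta\psi(\rho)\ge\psi''-\Big(\frac{p-1}\rho+\frac{c_0}R\Big)\psi'=e^{c_0\rho/R}\Big(\psi_0''-\frac{p-1}\rho\psi_0'\Big)\ge\psi_0^{1/m}.
\]
Fix $A\ge e^{c_0/(m-1)}$, independent of $x$, with $A\psi_0(2R_0)>\max_{\overline B_{2R_0}}v$. Then $A\psi(\rho)$ is a subsolution of \eqref{eq:E} in $\mathcal A$ which vanishes on $\{\rho=R_0\}$.

If we had $v\ge A\psi(3R/4)$ on $B_{R/4}(x)$, the maximum principle would give $v\ge A\psi(\rho)$ in $\mathcal A$. This is false at the point of a minimizing geodesic from $o$ to $x$ where $r=\rho=2R_0$. Hence
\[
\inf_{B_{R/4}(x)}v\le Ae^{c_0}(R^2\log R)^{m'}.
\]
On $B_{R/2}(x)$ we have $\Ric\ge-4(d-1)\kappa_*^2R^{-2}$. So \eqref{eq:harnack} gives $v(x)\le C(R^2\log R)^{m'}$, as required.

\medskip\noindent\textbf{Part (ii).}
Let first $\alpha=2$, and write $\kappa^2=b(b+1)$ with $b>b_*$. Consider the metric $dr^2+h(r)^2g_{\mathbb S^{d-1}}$ with
\[
h(r)=r\,(1+r^2)^{-(b+1)/2}.
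\]
One computes
\[
\frac{h''}h=\frac{(b+1)(br^2-3)}{(1+r^2)^2},\qquad
\frac{(h')^2-1}{h^2}\le\frac{(1-br^2)^2-1}{r^2(1+r^2)^2}\le\frac{b^2}{1+r^2}.
\]
So all sectional curvatures are at least $-\kappa^2/(1+r^2)$.

Let $a=h^{d-1}$ and $\beta=(d-1)b$. Put $H(r)=\int_1^ra^{-1}$ for $r\ge1$ and $H=0$ on $[0,1]$. At infinity $a\asymp r^{-\beta}$ and $H\asymp r^{1+\beta}$. Since $\beta>\frac{m+1}{m-1}$,
\begin{equation}\label{eq:finite}
\int_1^\infty a\,(1+H)^{1/m}\,dr<\infty .
\end{equation}
For $A\ge1$ let $v_A$ be the radial solution of \eqref{eq:E} with $v_A(0)=A$. Its flux $F=av_A'$ satisfies $F(0)=0$ and $F'=av_A^{1/m}$, so it is increasing. For $r\ge1$ we get $v_A\le v_A(1)+FH$, and then
\[
F'\le a\,(1+H)^{1/m}\,(v_A(1)+F)^{1/m}.
\]
By \eqref{eq:finite}, $v_A$ is defined for all $r$ and $F$ is bounded. In particular $v_1\le C(1+H)$. On the other hand $v_A\ge A$, so $F(1)\ge cA^{1/m}$ with $c=\int_0^1a$, and $v_A\ge A+cA^{1/m}H$. Thus $v_1\le\frac12v_A$ for large $A$, and Theorem \ref{thm:main} applies.

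For $\alpha<2$, multiply one of these metrics by a constant $\lambda^2$. Separated pairs persist, since $\lambda^{2m'}v$ is a profile for the new metric whenever $v$ is one for the old. The new metric has $\Ric\ge-(d-1)b(b+1)/(\lambda^2+r^2)$, which implies \eqref{eq:Ric} for large $\lambda$.
\end{proof}

\begin{remark}
Let $N_\pm=1+(d-1)\frac{1\pm\sqrt{1+4\kappa^2}}2$. The condition $m>m_c$ of \cite[Remark 4.7]{BS} reads $N_+(m-1)+2>0$. The condition $\kappa\le\kappa_*$ reads $N_-(m-1)+2\ge0$, so it involves the other root of the same indicial equation. As $m$ increases from $1$ to $\infty$, $(d-1)\kappa_*^2$ decreases from $\infty$ to $d/(d-1)$. Hence $\Ric\ge-\frac d{d-1}r^{-2}$ is the optimal bound of this form for uniqueness with all $m>1$. The examples in (ii) have finite volume, so no upper bound on volume growth implies the Widder property.
\end{remark}

\subsection{Coverings and Lie groups.}

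The proof of the second part of the next theorem is a nonlinear counterpart of the arguments by which Amir and Kozma \cite{AK} and Polymerakis \cite{Po} obtain positive harmonic functions from exponential growth.

\begin{theorem}\label{thm:groups}
Let $M$ be complete and let $m>1$.
\begin{enumerate}[(i)]
\item If $M$ satisfies volume doubling and the scale-invariant Poincar\'e inequality, then it has the Widder property.
\item If the isometry group of $M$ acts cocompactly and $M$ has the Widder property, then $R^{-1}\log\vol B_R\to0$ as $R\to\infty$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (i) follows from Lemma \ref{lem:crit} and from \eqref{eq:harnack} with $x=o$, since doubling implies polynomial volume growth.

For (ii), fix $\ell>0$. We claim that there is $R>\ell$ such that, for every $x\in M$ and all solutions $v_1,v_2$ of \eqref{eq:E} in $B_R(x)$,
\begin{equation}\label{eq:spread}
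v_1\le\tfrac12v_2\ \text{ and }\ v_1(x)\ge1\qquad\Longrightarrow\qquad v_2\ge1\ \text{ on }\overline B_\ell(x).
\end{equation}
Otherwise there are counterexamples $x_k,v_1^k,v_2^k$ with $R_k\to\infty$. Using isometries and passing to a subsequence, we may assume $x_k\to x$. The Ricci curvature is bounded, and $v_2^k<1$ somewhere in $\overline B_\ell(x_k)$. Applying \eqref{eq:harnack} along chains of unit balls, we see that $v_2^k$, and hence $v_1^k$, is locally uniformly bounded. Subsequences converge to solutions on $M$ with $v_1\le\frac12v_2$ and $v_1(x)\ge1$. This is a separated pair, which Theorem \ref{thm:main} excludes.

Now fix $0\le f\in C_c^\infty(B_1)$ with $\int f=1$. For $j\in\mathbb N$ consider the nonnegative solutions of
\[
-\Delta z+z^{1/m}=2^jf\ \text{ in }\Omega_k,\qquad z=0\ \text{ on }\partial\Omega_k .
\]
They increase with $k$ and are bounded by $(2^j\sup f)^m$, so they converge to a solution $z_j$ on $M$. Integrating the equation over $\Omega_k$, and noting that $2z$ is a subsolution of the problem with index $j+1$, we get
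\begin{equation}\label{eq:zj}
\int_Mz_j^{1/m}\le2^j,\qquad z_j\le\tfrac12z_{j+1}.
\end{equation}
Also $(1-\Delta)(1+z_j)\ge2^jf$, so by (F2) there is $j_0$ with $z_{j_0}\ge1$ on $\overline B_{R+1}$.

Suppose that $z_j\ge1$ on $\overline B_\rho$, where $\rho\ge R+1$. If $r(x)=\rho$, then $z_j$ and $z_{j+1}$ solve \eqref{eq:E} in $B_R(x)$. By \eqref{eq:spread} and \eqref{eq:zj}, $z_{j+1}\ge1$ on $\overline B_{\rho+\ell}$. By induction $z_{j_0+i}\ge1$ on $B_{i\ell}$, and \eqref{eq:zj} gives $\vol B_{i\ell}\le2^{j_0+i}$ for all $i$. Hence
\[
\limsup_{\rho\to\infty}\frac{\log\vol B_\rho}\rho\le\frac{\log2}\ell ,
\]
and $\ell$ is arbitrary.
\end{proof}

\begin{corollary}
Let $m>1$.
\begin{enumerate}[(i)]
\item A connected noncompact Lie group with a left-invariant metric has the Widder property if and only if it has polynomial volume growth.
\item An infinite normal Riemannian covering of a closed manifold, whose deck group is linear or solvable, has the Widder property if and only if the deck group is virtually nilpotent.
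\end{enumerate}
\end{corollary}

\begin{proof}
A connected Lie group has polynomial or exponential growth \cite{Gu}. A finitely generated linear or solvable group is either virtually nilpotent, and so of polynomial growth, or of exponential growth, by the theorems of Milnor, Wolf and Tits, see \cite[Chapter VII]{dlH}. In the polynomial cases, doubling and the Poincar\'e inequality hold by \cite[Section 5.6]{SC} and \cite{CSC}. Now apply Theorem \ref{thm:groups}.
\end{proof}

We do not know what happens for deck groups of intermediate growth.

\section{Applications. The Fast Diffusion Equation.}\label{sec:fde}

Equation \eqref{eq:E} also decides uniqueness when $0<m<1$. In this range every profile is an obstruction, because
\begin{equation}\label{eq:sepFDE}
u=((1-m)t)^{1/(1-m)}\,v^{1/m}
\end{equation}
solves the FDE with zero initial datum. The reduction of uniqueness to the absence of profiles is taken from \cite{GMPfast}, which builds on \cite{HP}. Our contribution is the elliptic part. Nonexistence of profiles was known under the curvature bound of \cite{GMPfast}, and also when $\liminf R^{-2}\log\vol B_R<\infty$, see \cite{PRS}.

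We write $q=1/m>1$ and $u^m=|u|^{m-1}u$. As in \cite{HP,BS}, a \emph{strong solution} is a distributional solution $u\in C([0,T);L^1_\loc(M))$, of arbitrary sign, with $\partial_tu\in L^1_\loc(M\times(0,T))$.

\begin{theorem}\label{thm:fde}
Let $0<m<1$.
\begin{enumerate}[(i)]
\item Let $M$ be complete, with
\begin{equation}\label{eq:test}
\int^\infty\frac{R\,dR}{\log(2+\vol B_R)}=\infty .
\end{equation}
Then every $0\le y\in L^q_\loc(M)$ with $\Delta y\ge y^q$ vanishes, and two strong solutions of the FDE with the same initial datum coincide.
\item There is a complete rotationally symmetric metric on $\R^d$ which is parabolic, hence stochastically complete, and for which the FDE has a positive strong solution with zero initial datum.
\end{enumerate}
\end{theorem}

\begin{proof}
\textbf{Part (i).}
Suppose $y\not\equiv0$. Being subharmonic, $y$ is locally bounded. Let $v_k\ge y$ solve $\Delta v_k=v_k^q$ in $\Omega_k$ with constant boundary value $\sup_{\Omega_k}y$. Let $R\ge1$, $\chi=\min\{1,(2-r/R)_+\}$ and $n=\frac{q+1}{q-1}$. For large $k$, testing with $v_k\chi^{2n}$ gives
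\[
\int v_k^{q+1}\chi^{2n}\le n^2\int v_k^2\chi^{2n-2}|\nabla\chi|^2 .
\]
By H\"older's inequality $\int_{B_R}v_k^{q+1}\le C(q)\vol B_{2R}$. The subharmonic functions $v_k$ are therefore locally uniformly bounded, and a subsequence converges to a profile $v\ge y$. It is positive by the strong maximum principle, hence smooth, and
\[
\int_{B_R}v^q\le C\vol B_{2R}.
\]
So the complete weighted manifold $(M,v^q\,d\mathrm{vol})$ also satisfies \eqref{eq:test}. By Grigor'yan's theorem \cite[Theorem 11.8]{Gr} it is stochastically complete. Its Laplacian is $\Delta_v=v^{-q}\operatorname{div}(v^q\nabla\,\cdot\,)$, and
\[
\Delta_v(v^{1-q})=(1-q)\,v^{-q}\Delta v=1-q .
\]
Thus $w=\exp(-v^{1-q})$ satisfies $0<w<1$ and $\Delta_vw\ge(q-1)w$. Between $w$ and $1$ there is then a solution of $\Delta_v\tilde w=(q-1)\tilde w$, which contradicts stochastic completeness \cite[Theorem 8.18]{Gr}.

Now let $u,\tilde u$ be strong solutions with the same initial datum. Kato's inequality gives $\partial_t|u-\tilde u|\le\Delta|u^m-\tilde u^m|$. For $T_1<T$ let $y=\int_0^{T_1}(T_1-t)\,|u^m-\tilde u^m|\,dt$. From $|u^m-\tilde u^m|\le2|u-\tilde u|^m$ and H\"older's inequality we get
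\[
\Delta y\ge\int_0^{T_1}|u-\tilde u|\,dt\ge c\,y^q
\]
for some $c>0$. The first assertion applies to a multiple of $y$. So $y=0$ and $u=\tilde u$.

\medskip\noindent\textbf{Part (ii).}
We prescribe the profile and solve for the metric. Let $v_0(r)$ be the Euclidean radial solution of $\Delta v_0=v_0^q$ with $v_0(0)=1$, defined on some interval $[0,2r_0]$, and let $t_0=v_0(r_0)$. Choose a smooth function $\omega>0$ on $[t_0,\infty)$, equal near $t_0$ to the derivative of the inverse function of $v_0$, such that
\[
\int_{t_0}^\infty\omega=\infty,\qquad\int_{t_0}^\infty e^{-J}=\infty,\qquad\text{where }J(t)=\int_{t_0}^t\tau^q\omega(\tau)^2\,d\tau .
\]
To achieve this, alternate unit intervals on which $\omega=1$ with intervals so long, and on which $\omega$ is so small, that each contributes at least $1$ to the second integral.

Put $v=v_0$ and $a=r^{d-1}$ on $[0,r_0]$. For $r\ge r_0$ define $v(r)$ and $a(r)$ by
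\[
r=r_0+\int_{t_0}^{v}\omega,\qquad a=c\,\omega(v)\,e^{J(v)},
\]
with $c$ chosen so that $a(r_0)=r_0^{d-1}$. Then $v'=1/\omega(v)$ and $(av')'=av^q$. This equation determines $a$ from $v$ and $a(r_0)$, so $a=r^{d-1}$ near $r_0$, and $a$ is smooth. The metric $dr^2+a^{2/(d-1)}g_{\mathbb S^{d-1}}$ is complete, and $v$ is a positive profile for it. It is parabolic because
\[
\int_{r_0}^\infty\frac{dr}a=\frac1c\int_{t_0}^\infty e^{-J}=\infty .
\]
The required solution is \eqref{eq:sepFDE}.
\end{proof}

\begin{remark}
Under \eqref{eq:Ric} one has $\log\vol B_R=O(R^2)$, so \eqref{eq:test} holds. Thus Theorem \ref{thm:fde} contains \cite[Theorem 4.9]{BS}, with no restriction on $\alpha$, $\kappa$ or $m\in(0,1)$.
\end{remark}

\begin{thebibliography}{99}
\bibitem{AK} G. Amir and G. Kozma, Every exponential group supports a positive harmonic function, arXiv:1711.00050.
\bibitem{AC} D. G. Aronson and L. A. Caffarelli, The initial trace of a solution of the porous medium equation, \emph{Trans. Amer. Math. Soc.} 280 (1983), 351--366.
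\bibitem{BC} Ph. B\'enilan and M. G. Crandall, Regularizing effects of homogeneous evolution equations, in \emph{Contributions to Analysis and Geometry}, Johns Hopkins Univ. Press, 1981, 23--39.
\bibitem{BCP} Ph. B\'enilan, M. G. Crandall and M. Pierre, Solutions of the porous medium equation in $\R^N$ under optimal conditions on initial values, \emph{Indiana Univ. Math. J.} 33 (1984), 51--87.
\bibitem{BS} D. Bianchi and A. G. Setti, Laplacian cut-offs, porous and fast diffusion on manifolds and other applications, \emph{Calc. Var. Partial Differential Equations} 57 (2018); arXiv:1607.06008.
\bibitem{Br} H. Brezis, Semilinear equations in $\R^N$ without condition at infinity, \emph{Appl. Math. Optim.} 12 (1984), 271--282.
\bibitem{CSC} T. Coulhon and L. Saloff-Coste, Vari\'et\'es riemanniennes isom\'etriques \`a l'infini, \emph{Rev. Mat. Iberoamericana} 11 (1995), 687--726.
\bibitem{DK} B. E. J. Dahlberg and C. E. Kenig, Non-negative solutions of the porous medium equation, \emph{Comm. Partial Differential Equations} 9 (1984), 409--437.
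\bibitem{DK2} B. E. J. Dahlberg and C. E. Kenig, Weak solutions of the porous medium equation, \emph{Trans. Amer. Math. Soc.} 336 (1993), 711--725.
\bibitem{Gr} A. Grigor'yan, \emph{Heat Kernel and Analysis on Manifolds}, AMS/International Press, 2009.
\bibitem{GIM} G. Grillo, K. Ishige and M. Muratori, Nonlinear characterizations of stochastic completeness, \emph{J. Math. Pures Appl.} 139 (2020), 63--82.
\bibitem{GIMP} G. Grillo, K. Ishige, M. Muratori and F. Punzo, A general nonlinear characterization of stochastic incompleteness, arXiv:2301.07942.
\bibitem{GMoP} G. Grillo, D. D. Monticelli and F. Punzo, The porous medium equation on noncompact manifolds with nonnegative Ricci curvature: a Green function approach, arXiv:2402.18706.
\bibitem{GMPS} G. Grillo, M. Muratori, T. Petitt and N. Simonov, A porous medium equation with rough weights: sharp Widder theory, arXiv:2506.08159.
\bibitem{GMPlarge} G. Grillo, M. Muratori and F. Punzo, The porous medium equation with large initial data on negatively curved Riemannian manifolds, \emph{J. Math. Pures Appl.} 113 (2018), 195--226.
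\bibitem{GMPmeasure} G. Grillo, M. Muratori and F. Punzo, The porous medium equation with measure data on negatively curved Riemannian manifolds, \emph{J. Eur. Math. Soc.} 20 (2018), 2769--2812.
\bibitem{GMPfast} G. Grillo, M. Muratori and F. Punzo, Fast diffusion on noncompact manifolds: well-posedness theory and connections with semilinear elliptic equations, \emph{Trans. Amer. Math. Soc.} 374 (2021), 6367--6396.
\bibitem{Gu} Y. Guivarc'h, Croissance polynomiale et p\'eriodes des fonctions harmoniques, \emph{Bull. Soc. Math. France} 101 (1973), 333--379.
\bibitem{dlH} P. de la Harpe, \emph{Topics in Geometric Group Theory}, Univ. of Chicago Press, 2000.
\bibitem{HP} M. A. Herrero and M. Pierre, The Cauchy problem for $u_t=\Delta u^m$ when $0<m<1$, \emph{Trans. Amer. Math. Soc.} 291 (1985), 145--158.
\bibitem{IM} K. Ishige and M. Murata, Uniqueness of nonnegative solutions of the Cauchy problem for parabolic equations on manifolds or domains, \emph{Ann. Scuola Norm. Sup. Pisa} 30 (2001), 171--223.
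\bibitem{LY} P. Li and S.-T. Yau, On the parabolic kernel of the Schr\"odinger operator, \emph{Acta Math.} 156 (1986), 153--201.
\bibitem{P} M. Pierre, Uniqueness of the solutions of $u_t-\Delta\varphi(u)=0$ with initial datum a measure, \emph{Nonlinear Anal.} 6 (1982), 175--187.
\bibitem{PRS} S. Pigola, M. Rigoli and A. G. Setti, Maximum principles on Riemannian manifolds and applications, \emph{Mem. Amer. Math. Soc.} 174 (2005), no. 822.
\bibitem{PRSbook} S. Pigola, M. Rigoli and A. G. Setti, \emph{Vanishing and Finiteness Results in Geometric Analysis}, Birkh\"auser, 2008.
\bibitem{PVV} S. Pigola, D. Valtorta and G. Veronelli, Approximation, regularity and positivity preservation on Riemannian manifolds, \emph{Nonlinear Anal.} 245 (2024).
\bibitem{Po} P. Polymerakis, Positive harmonic functions on groups and covering spaces, \emph{Adv. Math.} 379 (2021).
\bibitem{SC} L. Saloff-Coste, \emph{Aspects of Sobolev-Type Inequalities}, Cambridge Univ. Press, 2002.
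\bibitem{Vbook} J. L. V\'azquez, \emph{The Porous Medium Equation: Mathematical Theory}, Oxford Univ. Press, 2007.
\bibitem{Vhyp} J. L. V\'azquez, Fundamental solution and long time behavior of the porous medium equation in hyperbolic space, \emph{J. Math. Pures Appl.} 104 (2015), 454--484.
\bibitem{W} D. V. Widder, Positive temperatures on an infinite rod, \emph{Trans. Amer. Math. Soc.} 55 (1944), 85--95.
\end{thebibliography}

\end{document}
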